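# AN EXCEPTIONAL REAL UNIRULED 3-FOLD, AND THE NASH CONJECTURE FOR OPEN 3-MANIFOLDS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We construct a rationally connected real algebraic 3-fold whose real locus is a connected sum of two quaternionic space forms. This disproves the classification of orientable real uniruled 3-folds conjectured by János Kollár. We then show that every closed 3-manifold is a connected summand of the real locus of a smooth projective rational 3-fold. As a consequence, Nash's rationality conjecture holds for open 3-manifolds of finite type, and it holds for closed 3-manifolds if one singular point is allowed.

### Une variété uniréglée réelle exceptionnelle, et la conjecture de Nash pour les 3-variétés ouvertes

RÉSUMÉ. Nous donnons un contre-exemple à la classification des variétés uniréglées réelles orientables de dimension 3 conjecturée par János Kollár. Nous montrons ensuite que toute 3-variété fermée est un facteur, pour la somme connexe, du lieu réel d'une variété rationnelle projective lisse.

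## 1. INTRODUCTION

A closed 3-manifold $M$ is a *summand* of a 3-manifold $V$ if $V\cong M\# N$ for some $N$. Equivalently, the complement $M^\circ$ of an open ball in $M$ embeds in $V$. This paper is about the summands of real loci of uniruled varieties.

Nash conjectured that every closed connected manifold is the real locus of a rational variety [Na52]. Kollár showed that this is far from true in dimension 3. If $X$ is a uniruled real 3-fold and $X(\mathbb R)$ is orientable, then every component of $X(\mathbb R)$ is, up to connected sum with copies of $\mathbb{RP}^3$ and $S^1\times S^2$, one of the following [Ko01, Th. 6.6]:

1. a Seifert manifold;
2. a connected sum of lens spaces;
3. a torus bundle over the circle, or a manifold doubly covered by one;
4. one of finitely many possible exceptions.

Kollár conjectured that the manifolds in (1) and (2) all occur, and that no others do [Ko01, Conj. 6.7]; see also the introduction of [HM05b]. Huisman and Mangolte realized (1) and (2) [HM05a, HM05b]. Mangolte and Welschinger excluded Sol manifolds from orientable del Pezzo fibrations, which are the source of case (3) [MW12]. The possible exceptions in (4) come from singular Fano 3-folds. By a theorem of Viterbo and Eliashberg, none of them is hyperbolic [Kh02].

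We show that exceptions do exist. Let $Q_8=\{\pm1,\pm i,\pm j,\pm k\}$ act on the unit quaternions by left multiplication, and put $Q=S^3/Q_8$.

**Theorem 1.1.** *There is a rationally connected, and in particular uniruled, real 3-fold $X$ such that $X(\mathbb R)$ is diffeomorphic to $Q\#(-Q)$. This orientable manifold cannot be obtained from a manifold of type (1), (2) or (3) by adding copies of $\mathbb{RP}^3$ and $S^1\times S^2$. Hence Kollár's conjecture is false.*

If the real locus is allowed to be nonorientable, there is no restriction at all on its summands, even for rational varieties.

**Theorem 1.2.** *Every closed connected 3-manifold is a summand of the real locus of a smooth projective rational real 3-fold.*

For example, every closed hyperbolic 3-manifold is such a summand, although none is a real component of a uniruled variety.

**Corollary 1.3.** (a) *The interior of any compact connected 3-manifold with nonempty boundary is diffeomorphic to a nonsingular rational real algebraic set.*

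(b) *Every closed connected 3-manifold is homeomorphic to a rational real algebraic set with at most one singular point.*

Both statements are sharp. Every connected noncompact nonsingular real algebraic set is the interior of a compact manifold with boundary [AK81, Cor. 4.3], and Kollár's theorem shows that the singular point in (b) is in general unavoidable. Two weak forms of Nash's conjecture were known in dimension 3. Benedetti and Marin constructed rational models that are singular along curves ([BM92]; see also [Be21, Ch. 19]), and Kollár constructed smooth models that are not projective [Ko02]. We do not determine all the exceptions in (4), and we do not claim that the 3-fold of Theorem 1.1 is rational.

The proofs go as follows. Like the varieties of [HM05a], the 3-fold of Theorem 1.1 is a quotient by a finite group acting freely on the real points. Here the variety to be divided is a quartic double solid instead of a conic bundle (Section 2).

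For Theorem 1.2 we start, as in [BM92, Ko02], from the fact that any two closed 3-manifolds are related by blowing up and down points and knots (Section 3). The difficulty is to blow down a knot without losing projectivity. We do not contract the exceptional surface. Instead we replace a single one of its fibers by a 2-handle, which recovers the blown-down manifold up to a ball. The handle is produced by a weighted flip of a rational curve whose normal bundle is so negative that all varieties involved are projective (Section 4). The idea of adjusting a normal bundle by nonreal blow-ups is taken from [Ko02], where it leads to nonprojective flops.

**Conventions.** Unless we say otherwise, varieties and morphisms are defined over $\mathbb R$, and varieties are smooth, projective and geometrically irreducible. *Rational* means birational over $\mathbb R$ to a projective space. The real locus of a rational variety is connected. Real algebraic sets are those of [BCR98]. Resolutions of singularities are projective, and are isomorphisms over the smooth locus. Since homeomorphic 3-manifolds are diffeomorphic, we ignore corners.

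## 2. Quartic double solids

Identify $\mathbb R^4$ with the quaternions. The group $Q_8$ acts by signed permutations of the coordinates $x_1,\dots,x_4$, so it preserves
$$q=\sum x_n^2,\qquad f=\sum x_n^4,\qquad F=2q^2-3f .$$
Let
$$Y=\{w^2=F(x)\}\subset \mathbb P(1,1,1,1,2).$$
The group $Q_8$ acts on $Y$ by $g\cdot(x:w)=(gx:w)$. The element $-1$ acts trivially, so we obtain an action of $G=Q_8/\{\pm1\}$.

**Proposition 2.1.** *The variety $Y$ is a smooth Fano 3-fold. The group $G$ acts freely on $Y(\mathbb R)$, and $Y(\mathbb R)/G$ is diffeomorphic to $Q\#(-Q)$.*

*Proof.* We have $\partial F/\partial x_n=4x_n(2q-3x_n^2)$. Suppose that these derivatives all vanish at a complex point having exactly $m\geq1$ nonzero coordinates. Each such coordinate satisfies $3x_n^2=2q$, and summing gives $3q=2mq$. Then $q=0$, so these coordinates vanish, a contradiction. Thus $Y$ is a double cover of $\mathbb P^3$ branched along a smooth quartic. It is smooth, and $-K_Y=\mathcal O(2)$ is ample.

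Consider $f$ on the unit sphere $S^3$. At a critical point the nonzero coordinates have equal absolute values, so the critical values are $1,\frac12,\frac13,\frac14$. The value $1$ is taken exactly at the eight points of $Q_8\subset S^3$, and these are nondegenerate maxima. Hence $\{f\geq\frac23\}$ is a disjoint union of eight closed balls, permuted simply transitively by $Q_8$. Therefore
$$A=\{x\in S^3\mid F(x)\geq0\}=\{x\in S^3\mid f(x)\leq\tfrac23\}$$
satisfies $A/Q_8\cong Q^\circ$.

The manifold $\tilde A=\{(x,w)\in S^3\times\mathbb R\mid w^2=F(x)\}$ is the double of $A$, and $Y(\mathbb R)=\tilde A/\{\pm1\}$, where $-1$ acts on $x$ only. Since $Q_8$ acts freely on $S^3$, the group $G$ acts freely on $Y(\mathbb R)$. The quotient $\tilde A/Q_8$ is the double of $Q^\circ$, which is $Q\#(-Q)$. $\square$

In general a quotient variety has real points that do not come from real points. This does not happen here.

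**Proposition 2.2.** *The real locus of the normal variety $Y/G$ lies in its smooth locus, and is diffeomorphic to $Y(\mathbb R)/G$.*

*Proof.* A real point of $Y/G$ is the orbit of a point $y=(x:w)\in Y(\mathbb C)$ such that $\bar y=gy$ for some $g\in Q_8$. We have $x\neq0$, and $\bar x=\lambda gx$ for some $\lambda\in\mathbb C^*$. Since $g$ is a real matrix, conjugating gives
$$x=\bar\lambda g\bar x=|\lambda|^2g^2x .$$
Hence $g^2\neq-1$, that is, $g=\pm1$, and $y$ is real. By Proposition 2.1 the stabilizer of $y$ in $G$ is trivial, so $Y\to Y/G$ is étale at $y$. The statement follows. $\square$

*Remark* 2.3. An element $g\neq\pm1$ fixes $(x:w)$ exactly when $w=0$ and $x$ lies in one of the two eigenspaces of $g$. On each of the six eigenspaces, $q$ vanishes and $f$ has the form $2(s^4+t^4)$. Thus $G$ has 24 points with nontrivial stabilizer, and $Y/G$ is a terminal Fano 3-fold of Picard number 1 with twelve nonreal singular points of type $\frac12(1,1,1)$. For complex Fano quotients of this kind, see [Ca07].

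## 3. Knots and rational curves

A *knot* in a 3-manifold is a smoothly embedded circle; its normal bundle need not be orientable. *Blowing up* a point or a knot means replacing it by its projectivized normal bundle. We use the solution of the topological Nash conjecture, due to Akbulut and King [AK91] and to Benedetti and Marin [BM92]; see [Mi97] for all dimensions.

**Theorem 3.1.** *Every closed connected 3-manifold is obtained from $\mathbb{RP}^3$ by a finite sequence of blow-ups and blow-downs whose centers are points or knots.* $\square$

The next statement is also known [Ko02, §4]. We recall the argument.

**Proposition 3.2.** *Let $X$ be a rational 3-fold and let $K\subset X(\mathbb R)$ be a knot. There is a curve $\Gamma\subset X$, isomorphic to $\mathbb P^1$, such that $\Gamma(\mathbb R)$ is isotopic to $K$.*

*Proof.* By Bochnak and Kucharz [BK99], a parametrization of $K$ can be approximated in the $C^\infty$ topology by morphisms $\varphi\colon\mathbb P^1\to X$ that agree with it at two given points. After a small isotopy of $K$, we may assume that the images of these points form a very general pair in $X\times X$. Then $\varphi^*T_X$ is ample [Ko96, II.3.10].

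It follows that $\mathrm{Hom}(\mathbb P^1,X)$ is smooth at $\varphi$. Since $\dim X=3$, a general point of the component through $\varphi$ is an embedding [Ko96, II.3.14]. The real points near $\varphi$ are Zariski dense in that component, so one of them is an embedding. $\square$

## 4. Weighted flips

Let $\mathcal M$ be the compact Möbius band. The purpose of this section is to prove the following result.

**Theorem 4.1.** *Let $X$ be a rational 3-fold and let $B=\mathcal M\times[-1,1]$ be smoothly embedded in $X(\mathbb R)$. Let $V$ be obtained from $X(\mathbb R)\setminus\operatorname{int}B$ by attaching a 2-handle along the annulus $\partial\mathcal M\times[-1,1]$, and then removing an open ball from the interior of the handle. There is a rational 3-fold $X^+$ such that $V$ embeds in $X^+(\mathbb R)$.*

We first make a curve contractible, without changing the real locus.

**Lemma 4.2.** *Let $\Gamma\cong\mathbb P^1$ be a curve in a 3-fold $X$, and suppose that the normal bundle of $\Gamma(\mathbb R)$ in $X(\mathbb R)$ is nonorientable. There is a sequence $X_1\to X$ of blow-ups of nonreal points such that the strict transform $\Gamma_1$ of $\Gamma$ has the following properties.*

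1. *Its normal bundle is $\mathcal O(-a)\oplus\mathcal O(-b)$, where $a,b\geq2$ are coprime, $a$ is odd, $b$ is even, and $\max(a,b)\leq2\min(a,b)$.*
2. *There is a birational morphism $\pi\colon X_1\to X_2$ to a normal projective variety, which contracts $\Gamma_1$ to a real point $P$ and is an isomorphism elsewhere.*

*Proof.* Write the normal bundle of $\Gamma$ as $\mathcal O(k)\oplus\mathcal O(l)$. By hypothesis $k+l$ is odd, so we may take $k$ odd and $l$ even. Put $d=|k-l|$. Blowing up a pair of conjugate points of $\Gamma$ lowers both $k$ and $l$ by 2. Since $d$ is odd, we may therefore assume that $k\equiv1\pmod d$.

Let $H_0$ be a very ample line bundle and let $H=H_0^{\otimes 2dn}$ with $n$ large. Then $H\otimes I_\Gamma$ is generated by its global sections, and these sections embed $X\setminus\Gamma$. Since $H$ is the square of a very ample bundle, its real sections without real zeros form a nonempty open set for the Euclidean topology. Choose such a section $s$ whose zero divisor meets $\Gamma$ transversally, in a finite set $\Delta$. Let $X_1$ be the blow-up of $\Delta$, with exceptional divisor $E$.

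The set $\Delta$ consists of $e=H\cdot\Gamma$ complex points, so the normal bundle of $\Gamma_1$ is $\mathcal O(-a)\oplus\mathcal O(-b)$ with $a=e-k$ and $b=e-l$. As $2d$ divides $e$, the integer $a$ is odd, $b$ is even, and $\gcd(a,b)=\gcd(k,d)=1$. The inequalities in (1) hold for $n$ large.

By transversality, $s$ and $H^0(H\otimes I_\Gamma)$ together generate $H\otimes I_\Delta$. They therefore define a morphism $\psi\colon X_1\to\mathbb P^N$ with $\psi^*\mathcal O(1)=H(-E)$. This bundle has degree 0 on $\Gamma_1$ and is ample on $E$. Moreover, $\psi$ is injective on $X_1\setminus(E\cup\Gamma_1)=X\setminus\Gamma$. Hence $\Gamma_1$ is the only curve contracted by $\psi$, and the Stein factorization of $\psi$ gives (2). $\square$

Next we describe the local model. Let $a,b$ be as in Lemma 4.2, and let $\mathbb G_m$ act on $\mathbb A^4$ by
$$\lambda\cdot(u,v,x,y)=(\lambda u,\lambda v,\lambda^{-a}x,\lambda^{-b}y).$$
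Let $Z$ be the affine quotient and let $0\in Z$ be the image of the origin. Put
$$Z^-=\{(u,v)\neq0\}/\mathbb G_m,\qquad Z^+=\{(x,y)\neq0\}/\mathbb G_m .$$
The morphisms $Z^\pm\to Z$ are projective, and are isomorphisms over $Z\setminus\{0\}$. Their fibers over $0$ are curves.

The variety $Z^-$ is the total space of $\mathcal O(-a)\oplus\mathcal O(-b)$ over $\mathbb P^1$. The variety $Z^+$ is covered by the two charts
$$\{x\neq0\}=\mathbb A^3/\mu_a,\qquad\{y\neq0\}=\mathbb A^3/\mu_b,$$
with weights $(1,1,-b)$ and $(1,1,-a)$. Since $a$ and $b$ are coprime, both actions are free outside the origin.

The anticanonical class corresponds to the sum of the weights, $2-a-b<0$. Hence $K_{Z^-}$ and $-K_{Z^+}$ are ample over $Z$.

The following lemma is an instance of Grauert's linearization of negative neighborhoods [Gr62].

**Lemma 4.3.** *The pointed varieties $(X_2,P)$ and $(Z,0)$ have a common étale neighborhood, with residue field $\mathbb R$ at the marked point.*

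*Proof.* Let $\hat X$ be the formal completion of $X_1$ along $\Gamma_1$, and let $I$ be the ideal of $\Gamma_1$. Put $c=\min(a,b)$. We have $I/I^2=\mathcal O(a)\oplus\mathcal O(b)$, so $I^n/I^{n+1}$ is a sum of line bundles of degree at least $nc$.

Since $H^2$ vanishes on a curve, $\mathcal O(1)$ extends to a line bundle $L$ on $\hat X$. The obstruction to extending a section of $L^j$ from modulo $I^n$ to modulo $I^{n+1}$ lies in $H^1((I^n/I^{n+1})(j))$. This group vanishes if $nc+j\geq-1$.

Taking $j=1$ and $n\geq1$, we lift the homogeneous coordinates of $\Gamma_1$ to sections $u,v$ of $L$. The two summands of $I/I^2$ give sections of $(I/I^2)(-a)$ and $(I/I^2)(-b)$. Taking $j=-a,-b$ and $n\geq2$, and using $2c\geq\max(a,b)$, we lift these to sections $x$ of $IL^{-a}$ and $y$ of $IL^{-b}$.

The sections $u,v,x,y$ define a morphism $\hat X\to Z^-$. It maps $\Gamma_1$ isomorphically onto the zero section and induces an isomorphism of conormal bundles. Hence it identifies $\hat X$ with the completion of $Z^-$ along the zero section. By the theorem on formal functions, the complete local rings of $(X_2,P)$ and $(Z,0)$ are isomorphic over $\mathbb R$. Artin's approximation theorem [Ar69, Cor. 2.6] concludes the proof. $\square$

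*Proof of Theorem 4.1.* The manifold $B$ is a tubular neighborhood of a knot with nonorientable normal bundle. By Proposition 3.2 we may assume that this knot is $\Gamma(\mathbb R)$, with $\Gamma\cong\mathbb P^1$. Apply Lemma 4.2, and note that $X_1(\mathbb R)=X(\mathbb R)$.

*Step 1: the flip.* For a normal variety $T$ and an integer $m$, let $T^{(m)}$ be the blow-up of the reflexive sheaf $\mathcal O_T(mK_T)$. By this we mean the closure, in the projectivization of that sheaf, of the part lying over the smooth locus. It is projective over $T$, and its formation commutes with étale base change.

Suppose that $T'\to T$ is a projective birational morphism from a normal variety, that it contracts no divisor, and that $mK_{T'}$ is Cartier and relatively very ample. The direct image of $\mathcal O_{T'}(mK_{T'})$ is then $\mathcal O_T(mK_T)$, so $T'=T^{(m)}$. Since $K_{X_1}\cdot\Gamma_1=a+b-2>0$, a sufficiently divisible $m>0$ gives
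$$X_1=X_2^{(m)},\qquad Z^-=Z^{(m)},\qquad Z^+=Z^{(-m)} .$$
Define $X_3=X_2^{(-m)}$. This is a projective rational variety, possibly singular.

By Lemma 4.3, a Euclidean neighborhood of $P$ in $X_2(\mathbb C)$ is isomorphic to a neighborhood of $0$ in $Z(\mathbb C)$, compatibly with complex conjugation. Over these neighborhoods, the diagram
$$X_1\longrightarrow X_2\longleftarrow X_3$$
is isomorphic to
$$Z^-\longrightarrow Z\longleftarrow Z^+ .$$
Away from $P$, both morphisms to $X_2$ are isomorphisms.

*Step 2: the tube.* Since $a$ is odd and $b$ is even, $Z^-(\mathbb R)$ is the quotient of $\{u^2+v^2=1\}\subset\mathbb R^4$ by the involution
$$(u,v,x,y)\mapsto(-u,-v,-x,y).$$
For small $r>0$, the subset
$$B_r=\{|x|\leq r^a,\ |y|\leq2r^b\}\subset Z^-(\mathbb R)$$
is a tubular neighborhood of $\Gamma_1(\mathbb R)$. It is the product of the Möbius band $B_r\cap\{y=0\}$ with an interval. By uniqueness of tubular neighborhoods, we may assume that $B=B_r$ as subsets.

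The boundary of $B$ is a Klein bottle. The two curves $\partial\mathcal M\times\{0\}$ and $\{|x|=r^a,\ y=0\}$ each separate it into two Möbius bands. Such a curve is unique up to isotopy [Li63]. We may therefore assume that the handle of $V$ is attached along the annulus
$$C_r=\{|x|=r^a,\ |y|\leq r^b\}\subset\partial B_r .$$

*Step 3: the handle.* Consider the map
$$\mathbb R^3\to Z^+(\mathbb R),\qquad(u,v,t)\mapsto[u,v,1,t].$$
It is injective, because $a$ is odd and prime to $b$. Outside the origin it is a local diffeomorphism into the smooth locus. Let $R_r$ be the image of the solid cylinder $\{u^2+v^2\leq r^2,\ |t|\leq1\}$. For small $r$ we may view $R_r$ as a subset of $X_3(\mathbb R)$.

The axis $u=v=0$ of $R_r$ lies over $P$. If $\rho=\sqrt{u^2+v^2}>0$, then
$$[u,v,1,t]=[u/\rho,\ v/\rho,\ \rho^a,\ \rho^bt].$$
Thus the rest of $R_r$ corresponds to the subset $\{0<|x|\leq r^a,\ |y|\leq|x|^{b/a}\}$ of $B_r$. This subset meets $\partial B_r$ exactly in $C_r$, which is the image of the side $\rho=r$ of the cylinder. Consequently
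$$\bigl(X_1(\mathbb R)\setminus\operatorname{int}B_r\bigr)\cup R_r\subset X_3(\mathbb R)$$
is obtained from $X(\mathbb R)\setminus\operatorname{int}B$ by attaching a 2-handle along $C_r$.

The only singular point of $X_3$ in this set is the center of $R_r$. Removing a small ball around it leaves a copy of $V$ in the smooth locus of $X_3$. Any resolution $X^+$ of $X_3$ has the required property. $\square$

## 5. Algebraic models

*Proof of Theorem 1.1.* Let $X$ be a resolution of the variety $Y/G$ of Section 2. Real points of $X$ lie over real points of $Y/G$, and these are smooth by Proposition 2.2. With Proposition 2.1, this gives
$$X(\mathbb R)\cong Y(\mathbb R)/G\cong Q\#(-Q).$$
The Fano variety $Y$ is rationally connected [Ko96, V.2.13] and dominates $X$, so $X$ is rationally connected. Since it has a real point, $X$ contains a very free rational curve defined over $\mathbb R$ [Ko99]. In particular, it is uniruled over $\mathbb R$.

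The two prime summands of $Q\#(-Q)$ have the noncyclic finite fundamental group $Q_8$. By uniqueness of the prime decomposition, this manifold has no summand $\mathbb{RP}^3$ or $S^1\times S^2$, and it is not a connected sum of lens spaces. It is not a Seifert manifold, since the only closed orientable Seifert manifold that is not prime is $\mathbb{RP}^3\#\mathbb{RP}^3$ [Sc83, §3]. Finally, it is not of type (3), since those manifolds are aspherical and so have torsion-free fundamental group. $\square$

*Proof of Theorem 1.2.* Call a closed connected 3-manifold $M$ *admissible* if $M^\circ$ embeds in the real locus of a rational 3-fold. It suffices for this to embed $M$ with finitely many balls removed, since the balls can be enclosed in a single one. Clearly $\mathbb{RP}^3$ is admissible. By Theorem 3.1, we only need to prove the following: if $M'$ is the blow-up of $M$ at a point or along a knot, then $M$ is admissible if and only if $M'$ is.

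Suppose first that $M^\circ\subset X(\mathbb R)$, with $X$ rational. We may assume that the center of the blow-up lies in the interior of $M^\circ$. If it is a point, we blow up that point of $X$. If it is a knot, then by Proposition 3.2 we may change the embedding by an isotopy so that the knot becomes $\Gamma(\mathbb R)$ for a smooth curve $\Gamma$, and we blow up $\Gamma$. In both cases the new real locus contains $(M')^\circ$.

Conversely, suppose that $M'$ is admissible. If the center is a point, then $M'=M\#\mathbb{RP}^3$ contains $M^\circ$ as a proper compact subset, and we are done. So let the center be a knot $K$, with closed tubular neighborhood $T$. Cut $T$ along two meridian discs into two balls $T_0$ and $T_1$, and write
$$T_0=D^2\times[-1,1],\qquad K\cap T_0=\{0\}\times[-1,1].$$
The inverse image of $T_0$ in $M'$ is $B=\mathcal M\times[-1,1]$, where $\mathcal M$ is the blow-up of $D^2$ at its center.

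Choose the ball removed from $M'$ inside the inverse image of $\operatorname{int}T_1$. We obtain a rational 3-fold $X$ whose real locus contains both $M\setminus\operatorname{int}T$ and $B$. These two subsets meet exactly in the annulus
$$\partial D^2\times[-1,1]=\partial\mathcal M\times[-1,1].$$
By Theorem 4.1, there is a rational 3-fold $X^+$ whose real locus contains $M\setminus\operatorname{int}T$ with a punctured 2-handle attached along this annulus. Attaching the unpunctured handle amounts to gluing $T_0$ back in, and yields $M\setminus\operatorname{int}T_1$. Hence $X^+(\mathbb R)$ contains $M$ with two balls removed, and $M$ is admissible. $\square$

To deduce the corollary, we delete the unwanted part of the real locus by removing an algebraic subset. We use the spines of Akbulut and King [AK81, §3].

**Lemma 5.1** (Akbulut–King). *Let $N$ be a compact 3-manifold with boundary. There are finitely many smooth 2-spheres in general position in $\operatorname{int}N$, each bounding a ball, that cut $N$ into a collar of $\partial N$ and finitely many balls.*

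*Proof.* We recall the construction. Triangulate $N$ so that the complement $N_0$ of an open collar is a full subcomplex. For each vertex $v$ of $N_0$, let $t_v$ be its barycentric coordinate, and take the sphere $\{t_v=\frac1{10}\}$.

The piece on which all these $t_v$ are at most $\frac1{10}$ is the complement of a regular neighborhood of $N_0$, hence a collar. Every other piece is star-shaped about the barycenter of a simplex of $N_0$, and is a ball. Finally, smooth the arrangement. $\square$

*Proof of Corollary 1.3.* (a) Let $W$ be compact and connected, with $\partial W\neq\emptyset$. By Theorem 1.2 applied to the double of $W$, we may assume that $W\subset X(\mathbb R)$ for a rational 3-fold $X$. Apply Lemma 5.1 to $X(\mathbb R)\setminus\operatorname{int}W$. We obtain a union $S$ of spheres that cuts $X(\mathbb R)$ into one copy of $W$ and finitely many balls.

Each sphere bounds a ball, so it is the zero set of a smooth function on $X(\mathbb R)$ having $0$ as a regular value. Approximate these functions by regular functions. Since general position is stable, we may assume that the spheres are nonsingular algebraic surfaces.

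Form the graph whose vertices are the pieces and whose edges are the 2-dimensional faces of $S$. It is connected, because $X(\mathbb R)$ is. Choose a spanning tree, and choose one interior point on each face belonging to the tree. Let $X'$ be the blow-up of these points, and let $S'\subset X'(\mathbb R)$ be the strict transform of $S$.

Near a chosen point, $S$ separates a ball into two half-balls. After blowing up and cutting along $S'$, these half-balls are glued to each other along a disc, namely the exceptional $\mathbb{RP}^2$ cut along a line. Thus cutting $X'(\mathbb R)$ along $S'$ gives the boundary connected sum of the old pieces along the tree. All pieces but one are balls, so this sum is $W$. Therefore
$$U=X'(\mathbb R)\setminus S'\cong\operatorname{int}W .$$
The set $U$ is Zariski open in $X'(\mathbb R)$. It is therefore biregularly isomorphic to a nonsingular real algebraic set [BCR98, Ch. 3], and it is rational.

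(b) Apply (a) to $W=M^\circ$, so that $U$ is homeomorphic to $M$ minus a point. By [BCR98, Prop. 3.5.3], the one-point compactification of $U$ is a real algebraic set in which the complement of the added point is biregularly isomorphic to $U$. This set is rational, homeomorphic to $M$, and nonsingular away from that point. $\square$
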